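\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\p}{\partial}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator*{\esssup}{ess\,sup}
\numberwithin{equation}{section}

\begin{document}

\title[Unbounded amplification for the Boltzmann equation]{Unbounded amplification and instability of the vacuum for the Boltzmann equation with soft potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

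\begin{abstract}
We study the angular cut-off Boltzmann equation with soft potential ($-3<\gamma<0$) and prove that it has no maximum principle, not even up to a constant: smooth compactly supported data bounded by $1$ produce solutions of any prescribed height. It follows that for $\gamma<-2$ the vacuum is unstable in the Gaussian weighted $L^\infty$ space in which it is known to be stable for $\gamma>-2$. For $\gamma<-1$ we obtain a smooth datum with arbitrarily small amplitude, mass and energy whose solution blows up in finite or infinite time. Near a global Maxwellian on the torus, growth by any factor occurs at arbitrarily small relative entropy. The mechanism is evaporative cooling, driven by thin fast beams which are arranged along a Besicovitch set.
\end{abstract}

\keywords{Boltzmann equation, soft potential, large amplitude, instability of the vacuum, Besicovitch set}
\maketitle
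\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Kinetic theory describes a dilute gas by its phase-space density $F(t,x,v)\ge0$, where $t\ge0$, $x\in\Omega$ and $v\in\R^3$. For us $\Omega$ is either $\R^3$ or the torus $\T^3=\R^3/\Z^3$. The density obeys the Boltzmann equation
\begin{equation}\label{BE}
\p_tF+v\cdot\nabla_xF=Q(F,F),\qquad F(0,x,v)=F_0(x,v).
\end{equation}
The collision operator $Q=Q_+-Q_-$ consists of the gain and loss terms
\begin{equation*}
Q_+(G,F)(v)=\int_{\R^3}\int_{\S^2}B(v-u,\omega)G(u')F(v')\,d\omega du,\qquad Q_-(G,F)=\nu[G]F,
\end{equation*}
where $\nu[G](v)=\iint B(v-u,\omega)G(u)\,d\omega du$ and
\[
u'=u+[(v-u)\cdot\omega]\,\omega,\qquad v'=v-[(v-u)\cdot\omega]\,\omega .
\]
We work with soft potentials under Grad's cut-off. With $\cos\theta=(v-u)\cdot\omega/|v-u|$, this means
\begin{equation}\label{kernel}
B(v-u,\omega)=|v-u|^\gamma q_0(\theta),\qquad -3<\gamma<0,\qquad 0\le q_0(\theta)\le C|\cos\theta|,
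\end{equation}
where $q_0$ does not vanish almost everywhere. Multiplying $B$ by a constant amounts to multiplying $F$ by it. So we normalize $\int_{\S^2}q_0\,d\omega=1$, and then $\nu[G]=|\cdot|^\gamma*G$.

Transport only rearranges the values of $F$, so the amplitude $\|F(t)\|_{L^\infty}$ can be raised by collisions alone. Our aim is to find out by how much. The known Lyapunov functional does not answer this question. For the Maxwellian $\mu(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$, the H-theorem says that the relative entropy
\begin{equation*}
\mathcal E(F)=\int_{\T^3}\int_{\R^3}\Big(F\ln\frac F\mu-F+\mu\Big)\,dvdx
\end{equation*}
does not increase, and this allows $F$ to be very large on small sets.

Global solutions for general data exist in the renormalized sense \cite{DL}. They are not known to be bounded, and for hard spheres they need not be unique \cite{OAI}. Bounded solutions near $\mu$ were constructed for the kernel \eqref{kernel} by Guo \cite{Guo}. Duan, Huang, Wang and Yang \cite{DHWY} allowed large amplitude under integral smallness conditions, and bounded domains were treated in \cite{DW,DKL}. For soft potentials on $\T^3$, Ko, Lee and Park \cite{KLP} proved global existence and relaxation for data of any weighted amplitude $M_0$ with $\mathcal E(F_0)\le\epsilon_0(M_0)$; see also \cite{KK}. Their bound on the solution is exponential in $M_0$. Beyond these regimes there are conditional pointwise bounds for hard potentials \cite{HJKLP}, and Zhu \cite{Zhu} has obtained unconditional ones for hard spheres in one space dimension.

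The other classical regime is the neighborhood of the vacuum in $\R^3$. Its study began with Illner and Shinbrot \cite{IS} and Bellomo and Toscani \cite{BT}. If $-2<\gamma<0$ and $\|e^{|x|^2+|v|^2}F_0\|_{L^\infty}$ is small, then the solution is global and
\begin{equation}\label{vacuum}
\sup_{t\ge0}\|F(t)\|_{L^\infty}\le C\|e^{|x|^2+|v|^2}F_0\|_{L^\infty};
\end{equation}
see Alonso and Gamba \cite{AG}. For $-1\le\gamma<0$, smallness in a weighted $L^3_{x,v}$ space can be used instead \cite{HJ}. The range $-3<\gamma\le-2$ has remained open, as is recalled in \cite{HLPZ}. For the Landau equation in this range, Li \cite{Li} has shown that very regular solutions near the vacuum thermalize.

Less is known about growth. Blow-up occurs if the loss term is deleted \cite{ACI}, and it has been obtained for very hard potentials \cite{JSWZZ}. Chen and Holmer \cite{CH} and Chen, Shen and Zhang \cite{CSZ} proved ill-posedness in low Sobolev spaces by making a norm drop quickly. To our knowledge it was not known, for any kernel \eqref{kernel}, whether the ratio $\|F(t)\|_{L^\infty}/\|F_0\|_{L^\infty}$ is bounded by a universal constant. We prove that it is not, for any of them. As a consequence, the stability estimate \eqref{vacuum} is false for every $\gamma<-2$.

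\subsection{Weighted $L^\infty$ framework}
We write $\la v\ra=(1+|v|^2)^{1/2}$, $B_r=\{z\in\R^3:|z|\le r\}$, and
\[
\alpha=3+\gamma\in(0,3),\qquad \|f\|_k=\|\la v\ra^kf\|_{L^\infty},\qquad \|f\|_m=\|f/m\|_{L^\infty}
\]
for a number $k$ and a positive weight $m(v)$. We fix $\zeta\in C_c^\infty(\R^3)$ with $\one_{B_1}\le\zeta\le\one_{B_2}$. Functions on a torus are viewed as periodic functions on $\R^3$.

As a tool we use the equation with a bounded absorption coefficient $\sigma(t,x)\ge0$,
\begin{equation}\label{ABE}
\p_tF+v\cdot\nabla_xF+\sigma F=Q(F,F).
\end{equation}
A \emph{solution} of \eqref{ABE} on $[0,T]$ is a function $F\ge0$ with $\sup_{t\le T}\|F(t)\|_3<\infty$ which satisfies
\begin{equation}\label{duhamel}
F(t,x,v)=E(t,0)F_0(x-tv,v)+\int_0^tE(t,s)Q(F,F)(s,x-(t-s)v,v)\,ds
\end{equation}
for every $t$ and almost every $(x,v)$. Here $E(t,s)=\exp\{-\int_s^t\sigma(\tau,x-(t-\tau)v)\,d\tau\}\le1$. Equation \eqref{BE} is the case $\sigma=0$. By Lemma \ref{local}, each $F_0\ge0$ with $\|F_0\|_3<\infty$ has a unique solution on a maximal interval $[0,T^*)$, and $\|F(t)\|_3\to\infty$ as $t\to T^*$ if $T^*<\infty$.

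If $F$ solves \eqref{BE} and $a,\delta>0$, then so does
\begin{equation}\label{scaling}
F_{a,\delta}(t,x,v)=aF\big(a\delta^{3+\gamma}t,\ a\delta^{2+\gamma}x,\ v/\delta\big).
\end{equation}
The same is true for \eqref{ABE}, with $\sigma$ replaced by $a\delta^{3+\gamma}\sigma(a\delta^{3+\gamma}t,a\delta^{2+\gamma}x)$.

\subsection{Main result and scheme of the proof}
Both theorems hold for every angular kernel $q_0$ in \eqref{kernel}.

\begin{theorem}\label{main}
Let $-3<\gamma<0$ and $\Omega=\R^3$. For every $\Lambda>0$ there exist $F_0\in C_c^\infty(\R^3\times\R^3)$ with $0\le F_0\le1$ and a time $T<T^*$ such that the solution of \eqref{BE} satisfies
\[
\|F(T)\|_{L^\infty}\ge\Lambda .
\]
\end{theorem}

\begin{theorem}\label{cons}
Let $0<\epsilon<\frac14$ and $\Lambda>0$.
\begin{itemize}
\item[(a)] \emph{(Instability of the vacuum.)} Let $-3<\gamma<-2$, and let $\Omega=\R^3$ or $\T^3$. There is a smooth datum with $0\le F_0\le\epsilon\one_{\{|x|\le\epsilon,\,|v|\le\epsilon\}}$ such that $\|F(T)\|_{L^\infty}\ge\Lambda$ for some $T<T^*$.
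\item[(b)] \emph{(An unbounded solution.)} Let $-3<\gamma<-1$ and $\Omega=\R^3$. There is a smooth datum with $0\le F_0\le\epsilon\one_{\{|v|\le1\}}$, whose support has measure at most $\epsilon$, such that
\[
T^*<\infty\qquad\text{or}\qquad\limsup_{t\to\infty}\|F(t)\|_{L^\infty}=\infty .
\]
\item[(c)] \emph{(Growth at small relative entropy.)} Let $-3<\gamma<0$ and $\Omega=\T^3$, and let $w(v)\ge1$ be a locally bounded weight. There is a smooth datum $F_0=\mu+\sqrt\mu f_0\ge0$ with the mass, momentum and energy of $\mu$, with $f_0=0$ for $|v|\ge1$, and with $\mathcal E(F_0)\le\epsilon$, such that $F=\mu+\sqrt\mu f$ satisfies
\[
\|f(T)\|_{L^\infty}\ge\Lambda\|wf_0\|_{L^\infty}>0\qquad\text{for some }T<\min\{T^*,\epsilon\}.
\]
\end{itemize}
\end{theorem}

Part (a) and \eqref{vacuum} identify $\gamma=-2$ as the threshold for the stability of the vacuum. The data in (a) are small for every locally bounded weight in $(x,v)$, so no other weight restores stability. The datum in (b) has arbitrarily small mass, energy and entropy, and it is small in every $L^p$. Part (c) shows that the solutions of \cite{KLP} cannot be bounded by a fixed multiple of $M_0$ under an entropy condition that is independent of $M_0$.

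\begin{remark}
We do not decide which alternative holds in (b). In particular, finite-time blow-up and large-data global existence both remain open. We also leave open the endpoint $\gamma=-2$ in (a). Our data are smooth, but their derivatives are not small, and the proof gives no bound for $T$ in terms of $\Lambda$.
\end{remark}

The proof starts from a simple fact. If $F$ is constant on a ball of velocities and zero outside, then collisions raise its value at the center (Lemma \ref{ball}). They also round off the profile, so the gain is only a bounded factor. To gain again we would like to discard all particles outside a much smaller ball of velocities, on which the profile is again flat. This is the principle of evaporative cooling in atomic physics \cite{Hess}. The difficulty is that \eqref{BE} contains no device which removes particles according to their velocity.

We first allow an absorber $\sigma(t,x)$, which does not see the velocity. It can nevertheless select velocities through its shape. A Besicovitch construction gives a set in space-time which meets every line with slope in a given interval, and few of the lines with slope in a neighboring interval (Lemma \ref{selector}). An absorber on this set removes the fast particles and spares almost all of the slow ones. Alternating such selections with collisions, we reach any height for \eqref{ABE} (Proposition \ref{amplify}).

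We then produce the absorber from the gas itself. A beam of particles with speed of order $V$ and amplitude $V^{-(3+\gamma)}$ exerts a collision frequency of order one on slow particles. Its amplitude tends to zero as $V\to\infty$. The particles it hits acquire large speeds and leave, while the beam itself is hardly affected because the potential is soft. So the beam acts as a pure absorber in the limit (Proposition \ref{beam}). We control the error with a weight that has two velocity scales,
\begin{equation}\label{mV}
m_V(v)=\la v\ra^{-3}+V^{-\alpha}\la v/V\ra^{-3},\qquad V\ge1,
\end{equation}
for which the collision operator is bounded uniformly in $V$.

Two of these ideas have precedents. A specially placed family of particles is used to damp another one through the loss term in \cite{CH,CSZ}. The set in Lemma \ref{selector} is a variant of the binary-digit Besicovitch set in Keich \cite{Keich}, and it is a simple case of Falconer's sets with prescribed projections \cite{Fal}. We give full proofs of everything we use.

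Constants $C$ may depend on the kernel and may change from line to line.

\section{Preliminaries}

\subsection{Nonlinear term $Q(F,F)$}
In this subsection all functions depend on $v$ only.

\begin{lemma}\label{Qest}
For $f,g\ge0$ we have $\|\nu[f]\|_{L^\infty}\le C\|f\|_3$ and
\begin{align}
Q_+(f,f)&\le C\|f\|_{L^\infty}\,\nu[f],\label{Q1}\\
\|Q_\pm(f,g)\|_k&\le C_k\big(\|f\|_k\|g\|_3+\|f\|_3\|g\|_k\big),\qquad k\ge3,\label{Q2}\\
\|Q_\pm(f,g)\|_{m_V}&\le C\|f\|_{m_V}\|g\|_{m_V},\qquad V\ge1,\label{Q3}
\end{align}
where $C$ does not depend on $V$.
\end{lemma}

\begin{proof}
If $m$ is radial and nonincreasing, then $\nu[m]\le\nu[m](0)$ by rearrangement. The number $\nu[m](0)$ is finite for $m=\la v\ra^{-3}$, and by scaling it is the same for $m=V^{-\alpha}\la v/V\ra^{-3}$. This proves the bounds for $\nu$ and $Q_-$.

For the gain term we use Carleman's variables. Put $z=u-v$, $a=(z\cdot\omega)\omega$ and $b=z-a$. Then $v'=v+a$, $u'=v+b$, $a\perp b$, and $d\omega du=2|a|^{-2}db\,da$, where $db$ is area on the plane $a^\perp$. Since $q_0\le C|a|/|z|$,
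\begin{equation}\label{carleman}
Q_+(f,g)(v)\le C\iint f(v+b)g(v+a)\big(|a|^2+|b|^2\big)^{\frac{\gamma-1}2}\,d\Pi .
\end{equation}
The measure $d\Pi=|a|^{-1}db\,da=\delta(a\cdot b)\,da\,db$ is symmetric in $a$ and $b$. Hence $Q_+(f,g)\le C\{P(f,g)+P(g,f)\}$, where
\[
P(f,g)(v)=\iint_{|a|\le|b|}f(v+a)g(v+b)|b|^{\gamma-1}\,d\Pi .
\]
For fixed $b$, the variable $a$ ranges over a disc of area $\pi|b|^2$. Thus $P(f,g)\le\pi\|f\|_{L^\infty}\nu[g]$, which is \eqref{Q1}.

Let $R=|v|$. We use the same bound on the region $|v+a|\ge R/4$. On the region $|v+a|<R/4$ we have $|a|\ge3R/4$. The identity $|v+a|^2+|v+b|^2=|v|^2+|v+a+b|^2$ then gives $|v+b|\ge R/2$, and so $|b|\le3|v+b|$. Therefore, if $g\le m$ with $m$ radial and nonincreasing,
\begin{equation}\label{Pest}
P(f,g)(v)\le C\,\nu[g](v)\esssup_{|u|\ge R/4}f(u)+\frac CR\,I(f)J(m),
\end{equation}
where $I(f)=\int_{|u|\le R}f\,du$ and $J(m)=\int_{R/4}^\infty m(r)r^\gamma\,dr$. The first term is bounded as required for \eqref{Q2} and \eqref{Q3}. For the second term we note that
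\begin{equation}\label{IJ}
I(f)\le C\min\big\{R^3\|f\|_{L^\infty},\ R^{-\gamma}\|\nu[f]\|_{L^\infty}\big\},\qquad J(m)\le CR^{-2}\nu[m](0).
\end{equation}
So $R^{-1}I(f)J(m)\le C\|f\|_{L^\infty}\nu[m](0)$, which suffices when $R\le1$. If $R\ge1$, then $J(\la\cdot\ra^{-k})\le CR^{1+\gamma-k}$, and
\begin{equation}\label{IJk}
R^{-1}I(f)J(\la\cdot\ra^{-k})\le C\|\nu[f]\|_{L^\infty}R^{-k}.
\end{equation}
This proves \eqref{Q2}.

For \eqref{Q3} write $m_V=m'+m''$, with $m'=\la v\ra^{-3}$. In view of \eqref{IJk}, it remains to bound $R^{-1}I(m_V)J(m'')$ for $R\ge1$. If $R\ge V$, then $J(m'')\le CR^{1+\gamma}m''(R)$, and \eqref{IJ} gives the bound $Cm''(R)$. Let $1\le R\le V$, so that $R^{-3}+V^{-\alpha}\le Cm_V(R)$. By \eqref{IJ}, $R^{-1}I(m'')J(m'')\le CV^{-\alpha}$. Next, $r^\gamma\le CR^{2\gamma/3}r^{\gamma/3}$ for $r\ge R/4$, and $\gamma/3>-1$. Hence
\[
J(m'')\le CR^{2\gamma/3}V^{-\alpha}\int_0^\infty\la r/V\ra^{-3}r^{\gamma/3}\,dr=CR^{2\gamma/3}V^{-2\alpha/3}.
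\]
Since $I(m')\le C\ln(2+R)$ and $\gamma<0$, Young's inequality yields
\begin{equation}\label{young}
R^{-1}I(m')J(m'')\le CR^{-1}V^{-2\alpha/3}\le C\big(R^{-3}+V^{-\alpha}\big).
\end{equation}
This proves \eqref{Q3}.
\end{proof}

\begin{lemma}\label{ball}
There are $r_0\in(0,1)$ and $q_*>0$ such that $Q(\one_{B_1},\one_{B_1})(v)\ge q_*$ for $|v|\le r_0$.
\end{lemma}

\begin{proof}
With $z,a,b$ as above and $|v|\le1$,
\[
Q(\one_{B_1},\one_{B_1})(v)=\iint|z|^\gamma q_0(\theta)\big[\one_{B_1}(v+a)\one_{B_1}(v+b)-\one_{B_1}(v+z)\big]\,d\omega dz .
\]
The integrand is supported in $|z|\le3$, so the integral is continuous at $v=0$ by dominated convergence. At $v=0$ the bracket equals $1$ if $1<|z|\le1/\max\{|\cos\theta|,|\sin\theta|\}$, and it equals $0$ otherwise. Hence the integral is positive at $v=0$.
\end{proof}

\subsection{Stability estimates}
The absorption has a favorable sign in \eqref{duhamel}, so the constants below do not depend on $\sigma$.

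\begin{lemma}\label{stab}
Let $m=\la v\ra^{-3}$ or $m=m_V$, and let $M,T>0$. There are $e_0,C_0>0$, independent of $V$, with the following property. Suppose that $\sup_{t\le T}\|\bar F(t)\|_m\le M$ and
\[
\p_t\bar F+v\cdot\nabla_x\bar F+\sigma\bar F=Q(\bar F,\bar F)+\cR
\]
along characteristics. Let $F_0\ge0$, and suppose that
\[
e:=\|F_0-\bar F(0)\|_m+\sup_{t\le T}\Big\|\int_0^t|\cR|(s,x-(t-s)v,v)\,ds\Big\|_m\le e_0 .
\]
Then the solution of \eqref{ABE} with datum $F_0$ exists on $[0,T]$, and $\sup_{t\le T}\|F(t)-\bar F(t)\|_m\le C_0e$.
\end{lemma}

\begin{proof}
Let $d(t)=\|F(t)-\bar F(t)\|_m$ for $t<T^*$, $t\le T$. By \eqref{duhamel} and Lemma \ref{Qest},
\[
d(t)\le y(t):=e+C\int_0^t(2M+d(s))d(s)\,ds .
\]
As long as $y\le1$ we have $y'\le C(2M+1)y$, and so $y\le C_0e$ with $C_0=\exp\{C(2M+1)T\}$. Take $e_0=1/(2C_0)$. Then $y$ never reaches $1$. For fixed $V$ the norm $\|\cdot\|_m$ is equivalent to $\|\cdot\|_3$, so $T^*>T$.
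\end{proof}

\begin{lemma}\label{decay}
Let $F$ be a solution of \eqref{ABE} on $[0,T]$ with bounded, compactly supported datum. Then $\sup_{t\le T}\|F(t)\|_4<\infty$, and
\[
\lim_{\rho\to\infty}\ \sup_{t\le T}\ \esssup_{|x|+|v|\ge\rho}\ \la v\ra^3F(t,x,v)=0 .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{local}, $\|F(t)\|_4\le M$ on $[0,T]$ for some $M$. Suppose $F_0=0$ for $|x|\ge\rho_0$. For $W\ge1$, let $d(t)$ be the essential supremum of $\la v\ra^3F(t,x,v)$ over $|x|\ge\rho_0+Wt$ and $v\in\R^3$. The velocities $|v|\ge W$ contribute at most $M/W$. If $|v|\le W$, the backward characteristic stays in the region $|x|\ge\rho_0+Ws$. Thus \eqref{duhamel} and \eqref{Q2} give $d(t)\le M/W+CM\int_0^td(s)\,ds$. Hence $d\le Me^{CMT}/W$, and we let $W\to\infty$.
\end{proof}

\begin{lemma}\label{ae}
Let $F_n$ and $F$ be solutions of \eqref{BE} on $[0,T]$ with $\|F_n(t)\|_3,\|F(t)\|_3\le M$. If $F_n(0)\to F(0)$ almost everywhere, then $F_n(t)\to F(t)$ almost everywhere for each $t\le T$.
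\end{lemma}

\begin{proof}
Let $h=\limsup_n|F_n-F|$ and $g=M\la v\ra^{-3}$, so that $h\le2g$. By \eqref{duhamel} and the reverse Fatou lemma,
\[
h(t,x,v)\le\sum_\pm\int_0^t\big[Q_\pm(h,g)+Q_\pm(g,h)\big](s,x-(t-s)v,v)\,ds .
\]
Hence $\|h(t)\|_3\le CM\int_0^t\|h(s)\|_3\,ds$, and $h=0$.
\end{proof}

The next estimate is a localized form of the weak--strong argument of Lions \cite{Lions}. Its constant depends on the amplitude of only one of the two solutions.

\begin{lemma}\label{L1}
Let $F$ and $U$ be solutions of \eqref{BE} on $[0,T]\times\R^3\times\R^3$ with $\|U(t)\|_3\le M$ and $\iint\la v\ra^2(F+U)(t)\,dvdx\le A$. Let $0\le\varphi\in C^1_c(\R^3_x)$, and suppose that $\varphi F(0)=\varphi U(0)$. Then
\[
\iint\varphi\,|F(T)-U(T)|\,dvdx\le AT\|\nabla\varphi\|_{L^\infty}e^{CMT}.
\]
\end{lemma}

\begin{proof}
Let $f=F-U$ and $H=\min\{F,U\}$. Since $0\le U-H\le|f|$,
\[
Q_+(U,U)-Q_+(F,F)\le Q_+(U,U)-Q_+(H,H)\le Q_+(|f|,U)+Q_+(U,|f|).
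\]
On the set $\{f<0\}$ we also have $F\nu[F]-U\nu[U]\le U\nu[|f|]$. Each of the three terms $Q_+(|f|,U)$, $Q_+(U,|f|)$ and $U\nu[|f|]$ has $v$-integral $\int|f|\nu[U]\,dv$. Collisions conserve mass, so
\[
\int\big(1-2\cdot\one_{\{f<0\}}\big)\big[Q(F,F)-Q(U,U)\big]dv=2\int_{\{f<0\}}\big[Q(U,U)-Q(F,F)\big]dv\le6\int|f|\nu[U]\,dv .
\]
Therefore $\frac d{dt}\iint\varphi|f|\le CM\iint\varphi|f|+A\|\nabla\varphi\|_{L^\infty}$, and Gronwall's inequality finishes the proof.
\end{proof}

\subsection{Velocity selector}
The following lemma is the geometric input. The function $s$ is opaque to all lines of slope slightly larger than $1$, and it is invisible to most lines of slope at most $1$.

\begin{lemma}\label{selector}
Let $0<\eta<\frac12$ and $0<\tau\le1$. There is a smooth function $s(t,y)\ge0$ on $\R^2$, periodic in $y$ with some period $p\le1$ and vanishing for $t$ outside a compact subset of $(0,\tau)$, such that $A(y,\xi)=\int_\R s(t,y+t\xi)\,dt$ satisfies
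\begin{align}
&A(y,\xi)\ge1/\eta&&\text{for all }y\in\R\text{ and }1+\eta\le\xi\le1/\eta,\label{opaque}\\
&\big|\{y\in[0,p]:A(y,\xi)>0\}\big|\le\eta p&&\text{for each }\xi\in[-1,1].\label{clear}
\end{align}
\end{lemma}

\begin{proof}
Let $N$ be a large even integer, and put
\[
\xi_j=1-\frac{4(j-1)}N\quad(1\le j\le N),\qquad h=\Big(\frac1\eta+3\Big)2^{-N},\qquad p_0=\frac\eta2 .
\]
For $d\in\{0,1\}^N$ define
\[
t_d=\sum_jd_j2^{-j},\qquad y_d=\sum_jd_j\xi_j2^{-j},\qquad z_d(\xi)=t_d\xi-y_d=\sum_jd_j(\xi-\xi_j)2^{-j}.
\]
Take $0\le\chi\in C_c^\infty((-2,2))$ with $\chi=1$ on $[-1,1]$, and set
\[
s_0(t,y)=\frac{2^N}\eta\sum_d\sum_{l\in\Z}\chi\big(2^N(t-t_d)\big)\,\chi\Big(\frac{y-y_d-lp_0}{2h}\Big),\qquad A_0(y,\xi)=\int_\R s_0(t,y+t\xi)\,dt .
\]

\textbf{(Case 1)} $1+\eta\le\xi\le1/\eta$. The numbers $c_j=\xi-\xi_j$ satisfy $\eta\le c_1\le\dots\le c_N\le\eta^{-1}+3$. List the points $z_d(\xi)$ in the lexicographic order of $d$. The list starts at $0$ and ends at $\sum_jc_j2^{-j}\ge p_0$. Each increment has the form
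\[
c_j2^{-j}-\sum_{i>j}c_i2^{-i}\le c_j2^{-N}\le h .
\]
So every point of $[0,p_0]$ lies within distance $h$ of some $z_d(\xi)$. Given $y$, we can thus find $l$ and $d$ with $|y-lp_0+z_d(\xi)|\le h$. For $|t-t_d|\le2^{-N}$ it follows that $|y+t\xi-y_d-lp_0|\le2h$. Hence $A_0(y,\xi)\ge2/\eta$.

\textbf{(Case 2)} $|\xi|\le1$. If $A_0(y,\xi)>0$, then $|y-lp_0+z_d(\xi)|\le4h+2^{1-N}\le5h$ for some $l$ and $d$. Choose $j\le N/2+1$ with $|\xi-\xi_j|\le4/N$. Then
\[
\sum_{i>j}|\xi-\xi_i|2^{-i}\le\frac4N\sum_{i>j}(i-j+1)2^{-i}\le\frac{12}N2^{-j}.
\]
So the first $j$ digits of $d$ determine $z_d(\xi)$ up to an error $12\cdot2^{-j}/N$. Modulo $p_0$, the set $\{y:A_0(y,\xi)>0\}$ is therefore covered by $2^j$ intervals of total length at most
\[
\frac{24}N+10h\,2^j\le\frac{24}N+20\Big(\frac1\eta+3\Big)2^{-N/2}.
\]
We fix $N$ so large that this is at most $\eta p_0$.

The function $s_0$ vanishes for $t\notin[-\frac12,\frac32]$. Put $s(t,y)=\frac4\tau s_0(\frac{4t}\tau-1,\frac{4y}\tau)$ and $p=\tau p_0/4$. Then $A(y,\xi)=A_0(\frac{4y}\tau+\xi,\xi)$, and \eqref{opaque} and \eqref{clear} follow.
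\end{proof}

\section{Amplitude estimate}

In this section $\Omega=\R^3$. We call $\sigma$ \emph{admissible} on $[0,T]$ if it is a finite sum
\begin{equation}\label{adm}
\sigma(t,x)=\sum_{j=1}^Js_j(t,x\cdot\bn_j),\qquad\bn_j\in\S^2,
\end{equation}
where each $s_j\ge0$ is smooth and bounded, has bounded gradient, and vanishes for $t$ outside a compact subset of $(0,T)$. The choice $\sigma=0$ is allowed. Let $\cS$ be the set of all states $F(T)$ such that $T\ge0$ and $F$ is a solution of \eqref{ABE} on $[0,T]$, with admissible $\sigma$ and with datum $F_0\in C_c^\infty(\R^3\times\R^3)$, $0\le F_0\le1$.

\subsection{Amplification with absorption}

\begin{proposition}\label{amplify}
We have $\sup_{G\in\cS}\|G\|_{L^\infty}=\infty$.
\end{proposition}

\begin{proof}
We use three properties of $\cS$.
\begin{itemize}
\item[(S1)] Every $G\in\cS$ has $\|G\|_4<\infty$. This follows from Lemma \ref{decay}.
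\item[(S2)] If a solution of \eqref{ABE} with admissible $\sigma$ starts in $\cS$, then it ends in $\cS$. This follows by concatenation.
\item[(S3)] If $G\in\cS$, $v_0\in\R^3$ and $\delta>0$, then $G(\delta^{1-\alpha}x,v_0+\delta v)\in\cS$.
\end{itemize}
For (S3), let $G=F(T)$. First replace $F$ by $F(t,x+(t-T)v_0,v+v_0)$, and then apply \eqref{scaling} with the parameters $(1,1/\delta)$. Both operations preserve admissibility and the class of data.

Suppose, for a contradiction, that there is $\Lambda\ge1$ with $G\le\Lambda$ for all $G\in\cS$. Call a number $c\ge1$ \emph{attainable} if there are $G_n\in\cS$ such that
\[
\iint_{B_\rho\times B_1}|G_n-c|\,dvdx\to0\qquad\text{for every }\rho>0 .
\]
The data $\zeta(x/n)\zeta(v)$ show that $1$ is attainable, and every attainable $c$ is at most $\Lambda$. We shall find $c_*>0$, depending only on $\Lambda$ and the kernel, such that for each attainable $c$ there is an attainable $c'\ge c+c_*$. This is the contradiction we want. Fix an attainable $c$ and a corresponding sequence $G_n$.

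\medskip
\textbf{(Step 1)} \emph{Selection.} Let $G\in\cS$ and $0<\eta<\frac12$. Choose unit vectors $\bn_1,\dots,\bn_J$ such that $\max_jv\cdot\bn_j\ge1+\eta/2$ whenever $|v|\ge1+\eta$. Let $s$ be given by Lemma \ref{selector}, with $\eta/(2J)$ in place of $\eta$ and with some $\tau\le1$. Put $\sigma=\sum_js(t,x\cdot\bn_j)$. The survival factor along the ray from $(x,v)$ is
\[
S(x,v)=\exp\Big\{-\int_0^\tau\sigma(t,x+tv)\,dt\Big\}=\exp\Big\{-\sum_jA(x\cdot\bn_j,v\cdot\bn_j)\Big\}\le1 .
\]
By \eqref{opaque},
\begin{equation}\label{S1}
S(x,v)\le e^{-1/\eta}\le\eta\qquad\text{for all $x$, if }1+\eta\le|v|\le1/\eta .
\end{equation}
By \eqref{clear} and $p\le1$,
\begin{equation}\label{S2}
\big|\{x\in B_\rho:S(x,v)<1\}\big|\le C\eta\rho^3\qquad\text{for }|v|\le1,\ \rho\ge1 .
\end{equation}
The existence time and the bound in Lemma \ref{local} do not depend on $\sigma$. So we may choose $\tau$ so small, depending on $\|G\|_3$ and $\eta$, that the solution of \eqref{ABE} with datum $G$ exists on $[0,\tau]$ and its final state $\tilde G\in\cS$ satisfies
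\[
\big|\tilde G(x+\tau v,v)-S(x,v)G(x,v)\big|\le C\tau\|G\|_3^2\la v\ra^{-3}\le\eta\la v\ra^{-3}.
\]
Here we used \eqref{duhamel} and \eqref{Q2}. For $|v|\ge1/\eta$ we have $G\le\eta\|G\|_4\la v\ra^{-3}$. Together with \eqref{S1} and $G\le\Lambda$, this gives
\[
\tilde G\le\Lambda\one_{\{|v|\le1+\eta\}}+\eta\,(1+\|G\|_4)\la v\ra^{-3}.
\]
By \eqref{S2}, for $\rho\ge1$,
\[
\iint_{B_\rho\times B_1}|\tilde G-c|\,dvdx\le\iint_{B_{\rho+1}\times B_1}|G-c|\,dvdx+C\Lambda\eta\rho^3 .
\]
We apply this to $G_n$, with $\eta_n>0$ so small that $\eta_n(1+\|G_n\|_4)\le1/(3n)$. After passing to a subsequence, we obtain $\tilde G_n\in\cS$ with
\begin{equation}\label{selected}
\|\tilde G_n\|_3\le13\Lambda,\qquad\tilde G_n\to c\one_{B_1}(v)\quad\text{almost everywhere in }\R^3\times\R^3 .
\end{equation}

\medskip
\textbf{(Step 2)} \emph{Collisions.} Let $F_n$ and $f$ be the solutions of \eqref{BE} with data $\tilde G_n$ and $c\one_{B_1}(v)$. By \eqref{selected} and Lemma \ref{local}, they exist on $[0,c_0/(13\Lambda)]$ with norm $\|\cdot\|_3$ at most $26\Lambda$. By uniqueness, $f$ does not depend on $x$. From \eqref{Q2} we get $\|f(t)-f(0)\|_3\le C\Lambda^2t$, and then
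\[
\big\|f(t)-c\one_{B_1}-tc^2Q(\one_{B_1},\one_{B_1})\big\|_3\le C\Lambda^3t^2 .
\]
Fix $t_*\in(0,c_0/(13\Lambda)]$ with $C\Lambda^3t_*\le q_*/2$, and put $c_*=t_*q_*/2$. These numbers depend only on $\Lambda$ and the kernel. Since $c\ge1$, Lemma \ref{ball} gives
\[
f(t_*,v)\ge c+c_*\qquad\text{for almost every }|v|\le r_0 .
\]
By (S2), $F_n(t_*)\in\cS$. By Lemma \ref{ae}, $F_n(t_*)\to f(t_*)$ almost everywhere.

\medskip
\textbf{(Step 3)} \emph{Magnification.} Choose a Lebesgue point $v_0$ of $f(t_*,\cdot)$ with $c':=f(t_*,v_0)\ge c+c_*$. Given an integer $i\ge1$, first choose $\delta>0$ so small that
\[
\iint_{B_i\times B_1}|f(t_*,v_0+\delta v)-c'|\,dvdx\le\frac1i .
\]
Then, by dominated convergence, choose $n$ so large that $G_i'(x,v)=F_n(t_*,\delta^{1-\alpha}x,v_0+\delta v)$ satisfies
\[
\iint_{B_i\times B_1}|G_i'(x,v)-f(t_*,v_0+\delta v)|\,dvdx\le\frac1i .
\]
By (S3), $G_i'\in\cS$. Hence $c'$ is attainable, and the proof is complete.
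\end{proof}

\subsection{Removal of the absorption}

\begin{proposition}\label{beam}
Let $F$ be a solution of \eqref{ABE} on $[0,T]$ with admissible $\sigma$ and with datum $0\le F_0\in C_c^\infty(\R^3\times\R^3)$. For every $\epsilon>0$ there is a solution $F^\sharp$ of the Boltzmann equation \eqref{BE} on $[0,T]$ such that $0\le F^\sharp(0)\in C_c^\infty(\R^3\times\R^3)$ and
\[
\sup_{t\le T}\|F^\sharp(t)-F(t)\|_{L^\infty}\le\epsilon .
\]
\end{proposition}

\begin{proof}
Write $\sigma$ as in \eqref{adm}, and choose unit vectors $\be_j\perp\bn_j$. The $j$-th beam will travel approximately in the direction $\be_j$. For $v\cdot\be_j>0$ put
\[
t_j(t,x,v)=t-\frac{x\cdot\be_j}{v\cdot\be_j},\qquad y_j(x,v)=x-\frac{x\cdot\be_j}{v\cdot\be_j}\,v .
\]
These are the time and the place at which the ray through $(t,x,v)$ crosses the plane $\be_j^\perp$. Both are constant along characteristics, and $y_j$ is homogeneous of degree zero in $v$. For $0<\beta\le\frac12$ choose $0\le\psi_j\in C_c^\infty(\R^3)$, supported in $\{|w-\be_j|\le\beta\}$, with $\int\psi_j(w)|w|^\gamma\,dw=1$.

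\medskip
\textbf{(Step 1)} \emph{The absorption that beams can produce.} Define
\[
\tilde\sigma(t,x)=\sum_j\int\psi_j(w)|w|^\gamma\,s_j\big(t,y_j(x,w)\cdot\bn_j\big)\,\zeta\big(\beta y_j(x,w)\big)\,dw .
\]
Then $0\le\tilde\sigma\le\sum_j\sup s_j$. On the support of $\psi_j$ we have $|y_j\cdot\bn_j-x\cdot\bn_j|\le2\beta|x|$ and $|y_j|\le4|x|$. Hence $\tilde\sigma\to\sigma$ locally uniformly as $\beta\to0$.

The function $F$ solves \eqref{ABE} with absorption $\tilde\sigma$ up to the error $\cR=(\tilde\sigma-\sigma)F$. By Lemma \ref{decay}, $\sup_t\|\cR(t)\|_3\to0$ as $\beta\to0$. By Lemma \ref{stab}, we can therefore fix $\beta$ such that the solution $\tilde F$ with absorption $\tilde\sigma$ and datum $F_0$ exists on $[0,T]$, and $|\tilde F-F|\le\epsilon/2$. Lemma \ref{decay} applies to $\tilde F$. In particular $\tilde F\le C\la v\ra^{-4}$. In the rest of the proof, constants may depend on $T$, $\sigma$, $\beta$ and $\tilde F$, but not on $V$.

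\medskip
\textbf{(Step 2)} \emph{The beams.} For $V\ge4$ define
\[
\Phi(t,x,v)=V^{-\alpha}\sum_j\psi_j(v/V)\,s_j\big(t_j(t,x,v),\,y_j(x,v)\cdot\bn_j\big)\,\zeta\big(\beta y_j(x,v)\big).
\]
It is smooth, it solves $\p_t\Phi+v\cdot\nabla_x\Phi=0$, and
\begin{equation}\label{Phi}
0\le\Phi\le CV^{-\alpha}\one_{\{V/2\le|v|\le3V/2\}}\le Cm_V .
\end{equation}
On the support of the $j$-th term of $\Phi(0)$ we have $|x\cdot\be_j|\le2VT$ and $|y_j|\le2/\beta$. So $\Phi(0)$ is compactly supported. The substitution $u=Vw$ gives
\[
\nu[\Phi](t,x,v)=\sum_j\int\psi_j(w)\Big|w-\frac vV\Big|^\gamma s_j\Big(t-\frac{x\cdot\be_j}{Vw\cdot\be_j},\,y_j(x,w)\cdot\bn_j\Big)\zeta\big(\beta y_j(x,w)\big)\,dw .
\]
Consequently,
\begin{equation}\label{nuPhi1}
\nu[\Phi]\to\tilde\sigma\quad\text{as $V\to\infty$, uniformly for $(t,x,v)$ in bounded sets.}
\end{equation}
If $\zeta(\beta y_j(x,w))\ne0$, then $x$ lies within distance $2/\beta$ of the line $\R w$. The set of such $w$ in the support of $\psi_j$ has measure at most $C\la x\ra^{-2}$. Since $\int_D|w-w_0|^\gamma\,dw\le C|D|^{\alpha/3}$ for every set $D$ and every $w_0$, we obtain
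\begin{equation}\label{nuPhi2}
\nu[\Phi](t,x,v)\le C\la x\ra^{-2\alpha/3}\qquad\text{for all }t,x,v .
\end{equation}

\medskip
\textbf{(Step 3)} \emph{The error.} Let $\bar F=\tilde F+\Phi$, so that $\|\bar F(t)\|_{m_V}\le C$. It satisfies $\p_t\bar F+v\cdot\nabla_x\bar F=Q(\bar F,\bar F)+\cR$, without absorption, where $\cR=\cR_1+\cR_2-\cR_3-\cR_4$ and
\[
\cR_1=(\nu[\Phi]-\tilde\sigma)\tilde F,\qquad\cR_2=\nu[\tilde F]\Phi,\qquad\cR_3=Q_+(\tilde F,\Phi)+Q_+(\Phi,\tilde F),\qquad\cR_4=Q(\Phi,\Phi).
\]
We claim that
\begin{equation}\label{claim}
\lim_{V\to\infty}\ \sup_{t\le T}\Big\|\int_0^t|\cR|(s,x-(t-s)v,v)\,ds\Big\|_{m_V}=0 .
\end{equation}

For $\cR_1$, the factor $\nu[\Phi]-\tilde\sigma$ is bounded by \eqref{nuPhi2}, and it tends to zero locally uniformly by \eqref{nuPhi1}. By Lemma \ref{decay}, $\sup_t\|\cR_1\|_{m_V}\le\sup_t\|\cR_1\|_3\to0$.

For $\cR_2$, the bound $\tilde F\le C\la v\ra^{-4}$ gives $\nu[\tilde F]\le C\la v\ra^\gamma$. By \eqref{Phi}, $\|\cR_2\|_{m_V}\le CV^\gamma\to0$.

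For $\cR_3$, split $\tilde F=F'+F''$ with $F'=\tilde F\one_{\{|v|\le V/4\}}$. Then $\|F''\|_{m_V}\le CV^{\alpha-4}$. By \eqref{Q3}, the contribution of $F''$ tends to zero in $\|\cdot\|_{m_V}$. In a collision between $F'$ and $\Phi$ the relative speed is at least $V/4$, and the outgoing speeds are at most $2V$. The integral of $\Phi$ over any plane in velocity space is at most $CV^{2-\alpha}$. Hence \eqref{carleman} and the symmetry of $d\Pi$ give
\begin{align*}
Q_+(F',\Phi)+Q_+(\Phi,F')&\le CV^{\gamma-1}V^{2-\alpha}\,\one_{\{|v|\le2V\}}\int\frac{\la v+a\ra^{-4}}{|a|}\,da\le CV^{-2}\la v\ra^{-1}\one_{\{|v|\le2V\}}\\
&=CV^{2\gamma/3}\,\la v\ra^{-1}V^{-2\alpha/3}\,\one_{\{|v|\le2V\}}\le CV^{2\gamma/3}m_V(v).
\end{align*}
The last step is Young's inequality, as in \eqref{young}. So $\sup_t\|\cR_3\|_{m_V}\to0$.

The term $\cR_4$ is not small pointwise, and here we use the time integral. By \eqref{Q1}, \eqref{Phi}, \eqref{nuPhi2} and conservation of energy,
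\[
|\cR_4(t,x,v)|\le CV^{-\alpha}\la x\ra^{-2\alpha/3}\one_{\{|v|\le3V\}} .
\]
Fix $L\ge1$. If $|v|\le L^2$, the integral of $|\cR_4|$ along a characteristic is at most $CV^{-\alpha}\le CV^{-\alpha}L^6m_V(v)$. If $|v|\ge L^2$, the characteristic spends a time at most $2/L$ in $B_L$, so the integral is at most
\[
CV^{-\alpha}\big(L^{-1}+L^{-2\alpha/3}\big)\one_{\{|v|\le3V\}}\le C\big(L^{-1}+L^{-2\alpha/3}\big)m_V(v).
\]
Letting $V\to\infty$ and then $L\to\infty$, we obtain \eqref{claim}.

Now apply Lemma \ref{stab} with the weight $m_V$, zero absorption, and the datum $F^\sharp(0)=F_0+\Phi(0)$. For large $V$ the solution $F^\sharp$ of \eqref{BE} exists on $[0,T]$, and $\sup_t\|F^\sharp-\tilde F-\Phi\|_{m_V}\to0$ as $V\to\infty$. Since $m_V\le2$ and $\Phi\le CV^{-\alpha}$, we have $|F^\sharp-\tilde F|\le\epsilon/2$ for large $V$.
\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{main}]
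By Proposition \ref{amplify} there is a solution $F$ of \eqref{ABE} on some interval $[0,T]$, with admissible absorption and datum $F_0\in C_c^\infty$, $0\le F_0\le1$, such that $\|F(T)\|_{L^\infty}\ge2\Lambda+1$. Proposition \ref{beam} with $\epsilon=1$ gives a solution $F^\sharp$ of \eqref{BE} with $0\le F^\sharp(0)\le2$ and $\|F^\sharp(T)\|_{L^\infty}\ge2\Lambda$. The rescaled solution $(F^\sharp)_{1/2,1}$ of \eqref{scaling} has the required properties at time $2T$.
\end{proof}

To pass to the torus we need one more lemma.

\begin{lemma}\label{periodic}
Let $F$ be a solution of \eqref{BE} on $[0,T]\times\R^3\times\R^3$ with datum $F_0\in C_c^\infty$. There are $L_0,e_1>0$ with the following property. Let $L\ge L_0$, let $G_0\ge0$ be $L\Z^3$-periodic in $x$, and suppose that $|G_0-F_0|\le e_1\la v\ra^{-3}$ for $x\in[-\frac L2,\frac L2]^3$. Then the periodic solution $G$ with datum $G_0$ exists on $[0,T]$, and $\|G(T)\|_{L^\infty}\ge\|F(T)\|_{L^\infty}-1$.
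\end{lemma}

\begin{proof}
Let $\zeta_L(x)=\zeta(8x/L)$, and let $\bar F$ be the periodic extension of $\zeta_LF$ from the cube. On the cube, $\bar F$ solves \eqref{BE} up to the error
\[
\cR=(v\cdot\nabla\zeta_L)F+\zeta_L(1-\zeta_L)Q(F,F).
\]
By Lemma \ref{decay} and \eqref{Q2}, $\sup_t\|\cR\|_3\to0$ and $\|\bar F(T)\|_{L^\infty}\to\|F(T)\|_{L^\infty}$ as $L\to\infty$. For large $L$ we also have $\bar F(0)=F_0$ on the cube. The conclusion follows from Lemma \ref{stab}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cons}]
(a) Take $F$ from Theorem \ref{main}, with $\Lambda/\epsilon+1$ in place of $\Lambda$, and let $F_0$ be supported in $B_\rho\times B_\rho$. The datum of $F_{\epsilon,\delta}$ is at most $\epsilon$, and it is supported in
\[
|x|\le\rho\,\epsilon^{-1}\delta^{-2-\gamma},\qquad|v|\le\rho\delta .
\]
Since $\gamma<-2$, both radii tend to zero with $\delta$. This proves (a) on $\R^3$. For $\T^3$, let $G$ be given by Lemma \ref{periodic}, where $L=\epsilon\delta^{2+\gamma}$ is large and $G_0$ is the periodic extension of $F_0$. Then $G_{\epsilon,\delta}$ has period $1$ and reaches the height $\Lambda$.

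\medskip
(b) For each $n\ge1$, take a solution from Theorem \ref{main} with $\Lambda=(n+2)/\epsilon$, and rescale it with the parameters $(\epsilon,\delta_n)$. This multiplies the measure of the support of the datum by $\epsilon^{-3}\delta_n^{-3-3\gamma}$, which is small for small $\delta_n$ because $\gamma<-1$. We thus obtain solutions $U_n$ of \eqref{BE} on intervals $[0,T_n]$ such that
\[
U_n(0)\in C_c^\infty,\qquad0\le U_n(0)\le\epsilon\one_{\{|v|\le1\}},\qquad|\operatorname{supp}U_n(0)|\le2^{-n}\epsilon,
\]
and $U_n(T_n)\ge n+1$ on a bounded set $D_n\subset\R^3\times\R^3$ of positive measure. Let $M_n=\sup_{t\le T_n}\|U_n(t)\|_3$. Choose $\rho_n\ge1$ so large that $B_{\rho_n}\times\R^3$ contains both $D_n$ and the support of $U_n(0)$, and such that
\begin{equation}\label{rhon}
4T_n\rho_n^{-1}\|\nabla\zeta\|_{L^\infty}e^{CM_nT_n}<|D_n| ,
\end{equation}
where $C$ is the constant of Lemma \ref{L1}. Choose points $x_n$ such that the balls $x_n+B_{2\rho_n}$ are disjoint, and put
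\[
F_0(x,v)=\sum_{n\ge1}U_n(0,x-x_n,v).
\]
The sum is locally finite, so $F_0$ is smooth and satisfies the conditions in (b).

Suppose that $T^*=\infty$. By conservation of mass and energy, $\iint\la v\ra^2F(t)\,dvdx\le2$, and the same bound holds for $U_n$. Apply Lemma \ref{L1} to $F(t,x+x_n,v)$ and $U_n$, with $\varphi=\zeta(x/\rho_n)$. By \eqref{rhon},
\[
\iint_{D_n}|F(T_n,x+x_n,v)-U_n(T_n,x,v)|\,dvdx<|D_n| .
\]
Hence $\|F(T_n)\|_{L^\infty}>n$ for every $n$. Since $F$ is bounded on bounded time intervals, it follows that $\limsup_{t\to\infty}\|F(t)\|_{L^\infty}=\infty$.

\medskip
(c) Let $K=2\sup_{B_1}(w/\sqrt\mu)$. Take a solution $U$ on $[0,T_1]$ from Theorem \ref{main}, with $K\Lambda+2$ in place of $\Lambda$. After rescaling with the parameters $(1,\delta)$, we may assume that its datum $U_0$ vanishes for $|v|\ge1$. Let $\phi_0,\dots,\phi_4$ denote $1,v_1,v_2,v_3,|v|^2$. These functions are linearly independent on the unit ball. So there are smooth $\chi_i(v)$, supported in the open unit ball, with $\int\chi_i\phi_j\,dv=\delta_{ij}$. For large $a$ and $x\in[-\frac12,\frac12]^3$ define
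\[
F_0(x,v)=\mu(v)+aU_0(ax,v)-a^{-2}\sum_{i=0}^4\chi_i(v)\iint U_0\phi_i\,dv'dx',
\]
where the last integral is over $\R^3\times\R^3$, and extend $F_0$ periodically. For large $a$ this function is smooth and positive. It has the mass, momentum and energy of $\mu$, it equals $\mu$ for $|v|\ge1$, and $0<\|wf_0\|_{L^\infty}\le Ka$. The integrand of $\mathcal E(F_0)$ is $O(a\ln a)$ on a set of measure $O(a^{-3})$. Elsewhere it is $O(a^{-4})$ and supported in $|v|\le1$. Hence $\mathcal E(F_0)\to0$ as $a\to\infty$.

The function $G_0(x,v)=a^{-1}F_0(x/a,v)$ has period $a$, and $|G_0-U_0|\le Ca^{-1}\la v\ra^{-3}$ on $[-\frac a2,\frac a2]^3$. For large $a$, Lemma \ref{periodic} gives a solution $G$ on $[0,T_1]$ with $\|G(T_1)\|_{L^\infty}\ge K\Lambda+1$. The solution with datum $F_0$ is $F=G_{a,1}$, and it exists up to the time $T=T_1/a$. Since $\mu\le1$,
\[
\|f(T)\|_{L^\infty}\ge\|F(T)\|_{L^\infty}-1\ge a(K\Lambda+1)-1\ge\Lambda\|wf_0\|_{L^\infty}.
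\]
Taking $a$ large gives $T<\epsilon$ and $\mathcal E(F_0)\le\epsilon$.
\end{proof}

\appendix
\section{Local Existence and Uniqueness}

\begin{lemma}\label{local}
There is $c_0>0$, depending only on the kernel, with the following property. Let $\sigma\ge0$ be bounded and measurable, and let $F_0\ge0$ satisfy $\|F_0\|_3\le M$. Then \eqref{ABE} has a unique solution on $[0,c_0/M]$, and $\|F(t)\|_3\le2M$ there. It extends to a maximal interval $[0,T^*)$, and $\|F(t)\|_3\to\infty$ as $t\to T^*$ if $T^*<\infty$. Moreover:
\begin{itemize}
\item[(i)] if $\|F_0\|_k<\infty$ for some $k\ge3$, then $\sup_{t\le T}\|F(t)\|_k<\infty$ for every $T<T^*$;
\item[(ii)] if $\sigma=0$ and $\iint\la v\ra^2F_0\,dvdx<\infty$, then mass and energy are conserved.
\end{itemize}
\end{lemma}

\begin{proof}
Let $F^0=0$, and define $F^{n+1}$ by
\[
\big(\p_t+v\cdot\nabla_x+\sigma+\nu[F^n]\big)F^{n+1}=Q_+(F^n,F^n),\qquad F^{n+1}(0)=F_0 .
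\]
By induction $F^n\ge0$, so the damping factor along characteristics is at most $1$. By \eqref{Q2},
\begin{equation}\label{iter}
\|F^{n+1}(t)\|_k\le\|F_0\|_k+C_k\int_0^t\|F^n(s)\|_3\|F^n(s)\|_k\,ds,\qquad k\ge3 .
\end{equation}
With $k=3$, this gives $\|F^n(t)\|_3\le2M$ for $t\le c_0/M$, if $c_0$ is small. The difference $g^n=F^{n+1}-F^n$ vanishes at $t=0$ and satisfies, for $n\ge1$,
\[
\big(\p_t+v\cdot\nabla_x+\sigma+\nu[F^n]\big)g^n=Q_+(g^{n-1},F^n)+Q_+(F^{n-1},g^{n-1})-\nu[g^{n-1}]F^n .
\]
Hence $\sup_t\|g^n\|_3\le Cc_0\sup_t\|g^{n-1}\|_3$. For small $c_0$ the sequence converges to a nonnegative solution. Uniqueness follows from \eqref{duhamel}, \eqref{Q2} and Gronwall's inequality. In particular, when $\sigma=0$, periodic data give periodic solutions. The existence time depends only on $M$, which yields the statement about $T^*$.

From \eqref{iter} we get $\|F^n(t)\|_k\le\|F_0\|_ke^{2C_kMt}$ by induction. This bound passes to the limit, and finitely many restarts prove (i). For (ii), the inequality $\la v'\ra^2\le\la v\ra^2+\la u\ra^2$ gives
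\[
\iint\la v\ra^2Q_+(F^n,F^n)\,dvdx\le2\|\nu[F^n]\|_{L^\infty}\iint\la v\ra^2F^n\,dvdx .
\]
So $\iint\la v\ra^2F^n(t)\,dvdx\le e^{CMt}\iint\la v\ra^2F_0\,dvdx$, and the same holds for $F$ by Fatou's lemma. Then $\la v\ra^2Q_\pm(F,F)$ are integrable in $(t,x,v)$, and the conservation laws follow from the invariance of $1$ and $|v|^2$ under collisions.
\end{proof}

\end{document}
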